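\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{indentfirst}
\usepackage[top=25mm, bottom=30mm, left=30mm, right=30mm]{geometry}
\newtheorem{Def}{\bf Definition}[section]
\newtheorem{Thm}[Def]{\bf Theorem}
\newtheorem{Lem}[Def]{\bf Lemma}
\newtheorem{Pro}[Def]{\bf Proposition}
\newtheorem*{Que}{\bf Question}
\newtheorem{ThmA}{\bf Theorem}
\renewcommand{\theThmA}{\Alph{ThmA}}
\newtheorem{CorA}[ThmA]{\bf Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Sf}{\mathcal{S}_{\rm factor}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\text{\rm id}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\Tr}{\operatorname{Tr}}
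\newcommand{\ovt}{\mathbin{\overline{\otimes}}}

\title{\bf The fundamental groups of tensor products\\ of full $\rm\bf II_1$ factors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that the formula $\cF(M\ovt N)=\cF(M)\cF(N)$ for fundamental groups of $\rm II_1$ factors is false, and for full factors we determine exactly how it fails. Subgroups $K_1,K_2,K$ of $\R_+^*$ are of the form $\cF(M)$, $\cF(N)$, $\cF(M\ovt N)$ for separable full $\rm II_1$ factors $M,N$ if and only if $K_1$ and $K_2$ are fundamental groups of separable $\rm II_1$ factors and $K$ contains $K_1K_2$ with countable index. This confirms a conjecture of Isono and Marrakchi. More generally, we describe all possible values of the fundamental groups of all tensor monomials in a countable family of separable full factors. For instance, every increasing sequence of countable subgroups of $\R_+^*$ is the sequence of fundamental groups of the tensor powers of one full $\rm II_1$ factor.
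\end{abstract}

\section{\bf Introduction and main theorems}

Murray and von Neumann \cite{MV43} attached to a $\rm II_1$ factor $M$ its amplifications $M^t$, $t>0$, and its \textit{fundamental group}
$$\cF(M):=\{t\in\R_+^*\mid M^t\simeq M\}.$$
Since the arrival of Popa's deformation/rigidity theory, this group has been computed for many factors. It can be trivial \cite{Po01}, an arbitrary countable subgroup of $\R_+^*$ \cite{Po03}, or uncountable and different from $\R_+^*$ \cite{PV08a}. We write $\Sf$ for the class of fundamental groups of separable $\rm II_1$ factors, where \textit{separable} always refers to the predual.

This article is concerned with the behavior of $\cF$ under tensor products. The identity $(M\ovt N)^{st}\simeq M^s\ovt N^t$ shows that $\cF(M\ovt N)$ contains $\cF(M)\cF(N)$. Isono \cite{Is16} asked when one has
\begin{equation}\label{formula}
\cF(M\ovt N)=\cF(M)\cF(N).
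\end{equation}
The unique prime factorization theorem of Ozawa and Popa \cite{OP03} gives \eqref{formula} for factors of hyperbolic groups. Isono proved it for arbitrary $N$ whenever $M$ is \textit{strongly prime}, for example a free product of diffuse algebras \cite{Is16}. Popa and Vaes \cite{PV08b} found factors with $\cF(M)\neq\R_+^*\neq\cF(N)$ and $\cF(M\ovt N)=\R_+^*$, but their examples satisfy \eqref{formula} as well.

The main general result is due to Isono and Marrakchi \cite[Theorem B]{IM19}: if $M$ and $N$ are separable and one of them is \textit{full} (i.e.\ does not have property Gamma), then
\begin{equation}\label{countable}
\cF(M\ovt N)/\cF(M)\cF(N)\quad\text{is countable}.
\end{equation}
They conjectured, in the paragraph following that theorem, that their result is optimal and that \eqref{formula} fails in general. Both \cite{Is16} and \cite{IM19} point out that no counterexample was available. We consider the following form of the problem.

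\begin{Que}
Which triples of groups are of the form $(\cF(M),\cF(N),\cF(M\ovt N))$?
\end{Que}

Our first theorem answers this question when one of the factors is full. It says that \eqref{countable} is the only restriction.

\begin{ThmA}\label{thmA}
For subgroups $K_1,K_2,K\leq\R_+^*$, the following conditions are equivalent.
\begin{itemize}
\item[$\rm(i)$] There are separable full $\rm II_1$ factors $M$ and $N$ such that
$$\cF(M)=K_1,\qquad \cF(N)=K_2,\qquad \cF(M\ovt N)=K.$$
\item[$\rm(ii)$] There are separable $\rm II_1$ factors with these fundamental groups, at least one of which is full.
\item[$\rm(iii)$] We have $K_1,K_2\in\Sf$ and $K_1K_2\subset K$, and $K/K_1K_2$ is countable.
\end{itemize}
\end{ThmA}

In particular, the tensor product of two factors with trivial fundamental group can have any prescribed countable fundamental group.

Theorem \ref{thmA} is a special case of a result on all tensor products that can be formed from a family of factors. Let $1\leq k\leq\infty$ and let $\mathcal D_k$ be the set of non-zero, finitely supported $k$-tuples $n=(n_j)_j$ of non-negative integers. We order $\mathcal D_k$ coordinatewise and denote its minimal elements by $e_j$.

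\begin{ThmA}\label{thmB}
For a family $(K_n)_{n\in\mathcal D_k}$ of subgroups of $\R_+^*$, the following conditions are equivalent.
\begin{itemize}
\item[$\rm(i)$] There are separable full $\rm II_1$ factors $M_j$ such that
$$\cF\big(\overline{\textstyle\bigotimes}_j\,M_j^{\ovt n_j}\big)=K_n\quad\text{for all }n\in\mathcal D_k.$$
\item[$\rm(ii)$] Each $K_{e_j}$ belongs to $\Sf$, we have $K_m\subset K_n$ whenever $m\leq n$, and for each $n$ the group $\prod_{j:\,n_j>0}K_{e_j}$ has countable index in $K_n$.
\end{itemize}
\end{ThmA}

Thus the product formula can hold for all proper subproducts of $M_1\ovt\cdots\ovt M_k$ and fail for the whole product. The case of a single factor gives the following.

\begin{CorA}\label{corC}
For any countable subgroups $K_1\leq K_2\leq\cdots$ of $\R_+^*$, there is a separable full $\rm II_1$ factor $M$ with $\cF(M^{\ovt n})=K_n$ for all $n\geq1$.
\end{CorA}

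The source of the additional elements of the fundamental group is simple. If $M\simeq M\ovt P^t$ and $N\simeq N\ovt P$, then $M\ovt N\simeq M\ovt P^t\ovt N\simeq(M\ovt N)^t$. Full factors that absorb a given full factor were constructed in \cite[Section 9]{IM19}, as crossed products of infinite tensor products. Absorbing factors with property (T) were found recently by Chifan, Drimbe and Ioana \cite{CDI26}. The difficulty is to exclude all other isomorphisms, and to make the absorption take effect only in prescribed tensor products.

We do this by extending the construction of \cite{IM19} to Stone spaces. We put a strongly prime factor at each isolated point of a Stone space $X$, and let the locally constant functions from $X$ to a hyperbolic group act on the tensor product. This gives a full factor $M(X)$, and disjoint unions of spaces correspond to tensor products of factors. Our main technical result, Theorem \ref{rigidity}, shows that any isomorphism between two such factors induces a homeomorphism, which asymptotically respects the actions and the sizes of the factors at the isolated points. Its proof combines the theorem of Popa and Vaes on crossed products by hyperbolic groups \cite{PV12}, Popa's spectral gap principle \cite{Po06}, dual coactions as used in \cite{PV09}, and the flip automorphisms of \cite{IM19}.

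We then choose the data so that the isomorphism class of $M(X)$ records the mass of $X$ for a measure with values in a commutative monoid. Such measures come from the work of Ketonen and Dobbertin on countable Boolean algebras \cite{Ke78,Do83}.

We note two limitations. Our factors have tensor decompositions of unbounded length, so they do not decide whether \eqref{formula} holds for prime factors. Also, we prove no upper bound on $\cF(M\ovt N)$ when neither factor is full.

\section{\bf Preliminaries}

All von Neumann algebras, apart from basic constructions, are separable and carry a faithful normal tracial state $\tau$. Subalgebras are unital and conditional expectations preserve $\tau$.

\subsection*{\bf Intertwining and relative amenability}

For $A,B\subset M$, we write $A\preceq B$ if the following equivalent conditions hold \cite{Po01,Po03}.
\begin{itemize}
\item There is no sequence $a_n\in\mathcal U(A)$ with $\|E_B(xa_ny)\|_2\to0$ for all $x,y\in M$.
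\item $L^2(M)$ has a non-zero $A$-$B$-subbimodule of finite right dimension.
\item $L^2\langle M,B\rangle$ has a non-zero $A$-central vector.
\end{itemize}
We say $A$ is \textit{amenable relative to} $B$ if $\langle M,B\rangle$ has an $A$-central state whose restriction to $M$ is $\tau$ \cite[Theorem 2.1]{OP07}. A crossed product $B\rtimes\Gamma$ is amenable relative to $B$ only if $\Gamma$ is amenable.

\begin{Thm}[{\cite[Theorem 1.4]{PV12}}]\label{PV}
Let $M=B\rtimes\Gamma$ for a trace preserving action of a hyperbolic group, and let $A\subset M$ be amenable relative to $B$. Then $A\preceq B$, or $\mathcal N_M(A)''$ is amenable relative to $B$.
\end{Thm}

The next lemma is a variant of \cite[Lemma 8.4]{IPP05}.

\begin{Lem}\label{conjugacy}
Let $M=A\rtimes\Gamma_1=B\rtimes\Gamma_2$, where $A,B$ are irreducible $\rm II_1$ subfactors and $\Gamma_1,\Gamma_2$ are torsion-free. If $A\preceq B$ and $B\preceq A$, then $A$ and $B$ are unitarily conjugate.
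\end{Lem}
\begin{proof}
The closed span of the $A$-$B$-subbimodules of $L^2(M)$ of finite right dimension is non-zero. By regularity it is an $M$-$M$-subbimodule, so it equals $L^2(M)$. There is also a non-zero $A$-$B$-subbimodule of finite left dimension. Taking the polar decomposition of a non-zero product of two bimodule projections, we get a non-zero subbimodule with both dimensions finite, and hence an irreducible one $H$.

Let $v_g$, $g\in\Gamma_2$, be the canonical unitaries. If $Hv_g\simeq H$, then $L^2(B)v_g$ embeds in $\overline H\otimes_AH$ by Frobenius reciprocity. The $B$-$B$-bimodules $L^2(B)v_g$ are irreducible and pairwise non-isomorphic, so these $g$ form a finite subgroup, which must be trivial. Thus the spaces $Hv_g$ are pairwise orthogonal. The projection onto their sum lies in $A'\cap M=\C$, so the sum is $L^2(M)$. Writing $p_H$ for the projection onto $H$, we get
$$\dim H_B=\sum_g\|p_H(v_g)\|_2^2=\sum_g\|p_{Hv_g^*}(1)\|_2^2=1.$$
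By symmetry the left dimension is also $1$. So there are an isomorphism $\theta\colon A\to B$ and a non-zero $\xi\in H$ with $a\xi=\xi\theta(a)$ for $a\in A$. Since $\xi\xi^*$ commutes with $A$, the vector $\xi$ is a multiple of a unitary.
\end{proof}

\subsection*{\bf Tensor factors}

Let $M$ be a $\rm II_1$ factor. A subfactor $A$ is a \textit{tensor factor} if $M=A\ovt A^c$, where $A^c:=A'\cap M$. We denote by $\sigma_A$ the automorphism of $M\ovt M$ which exchanges the two copies of $A$ and fixes the two copies of $A^c$. Note that
\begin{equation}\label{slice}
E_A(z)=(\tau\otimes\id)\sigma_A(z\otimes1),\qquad z\in M.
\end{equation}
We use the following facts on tensor factors $A$ and $B$. See \cite[Proposition 12]{OP03} and \cite[Section 3]{IM19} for the first two, and \cite[Lemma 2.6]{Is16}, which follows \cite{Sa09}, for the third.
\begin{itemize}
\item[(T1)] We have $A\preceq B$ if and only if $B^c\preceq A^c$.
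\item[(T2)] If $A\preceq B$ and $B\preceq A$, then $A$ and $B$ are stably unitarily conjugate and $\sigma_A\sigma_B$ is inner. In this case we write $A\sim B$.
\item[(T3)] If $A$ and $B$ commute, $L\subset M$ is regular, $A\preceq L$ and $B\preceq L$, then $A\vee B\preceq L$.
\end{itemize}
A tensor product of two $\rm II_1$ factors is full if and only if both are full \cite[Corollary 2.3]{Co75}. The second part of the next lemma follows the method of \cite{IM19}.

\begin{Lem}\label{unions}
Let $A_1\subset A_2\subset\cdots$ be tensor factors of $M$ and put $A_\infty:=\bigvee_nA_n$.
\begin{itemize}
\item[$(1)$] If $B\subset M$ and $A_n\preceq B$ for all $n$, then $A_\infty$ is amenable relative to $B$.
\item[$(2)$] If $B$ is a full tensor factor and $B\preceq A_\infty$, then $B\preceq A_n$ for some $n$.
\end{itemize}
\end{Lem}
\begin{proof}
(1) A non-zero projection of finite trace in $A_n'\cap\langle M,B\rangle$ defines a normal $A_n$-central state, whose restriction to $M$ has a density in $L^1(A_n^c)$. Averaging over $\mathcal U(A_n^c)$ and taking a weak$^*$ limit, we get an $A_n$-central state which is $\tau$ on $M$. A limit point of these states is $\tau$ on $M$ and is $\bigcup_nA_n$-central. By the Cauchy--Schwarz inequality, it is $A_\infty$-central.

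(2) Let $\mathcal A$ be the C$^*$-algebra generated by the left and right actions of $M$ on $L^2(M)$. By \cite[Theorem 2.1]{Co75}, there are $b_1,\dots,b_m\in\mathcal U(B)$ such that $\sum_l|b_l-b_l^{\rm op}|^2\in\mathcal A$ has kernel $L^2(B^c)$ and has $0$ as an isolated point of its spectrum. So its kernel projection $p$ belongs to $\mathcal A$, and $(b-b^{\rm op})p=0$ for all $b\in B$.

Since $E_{A_n}$ is a pointwise limit of convex combinations of inner automorphisms, the bimodule $L^2\langle M,A_n\rangle$ is weakly contained in $L^2(M)$. Since $E_{A_n}\to E_{A_\infty}$ pointwise, $L^2\langle M,A_\infty\rangle$ is weakly contained in $\bigoplus_nL^2\langle M,A_n\rangle$. Thus $\mathcal A$ acts on all these spaces. By assumption $p$ is non-zero on $L^2\langle M,A_\infty\rangle$, hence on some $L^2\langle M,A_n\rangle$. Its range consists of $B$-central vectors.
\end{proof}

The averaging argument in the next lemma is due to Christensen \cite{Ch79}.

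\begin{Lem}\label{close}
Let $A\sim B$ be $\rm II_1$ tensor factors of $M$ and let $0<\varepsilon<1$. Assume $\|a-E_B(a)\|_2\leq\varepsilon$ and $\|b-E_A(b)\|_2\leq\varepsilon$ for all $a\in\mathcal U(A)$, $b\in\mathcal U(B)$. Then $A\simeq B^s$ for some $s$ with $1-\varepsilon^2\leq s\leq(1-\varepsilon^2)^{-1}$.
\end{Lem}
\begin{proof}
Since $A\sim B$, the $A$-$B$-bimodule $L^2(M)$ is a multiple of an invertible bimodule. Let $s$ be the right dimension of this invertible bimodule, so that its left dimension is $1/s$ and $A\simeq B^s$. Then $A'\cap\langle M,B\rangle$ is a type I factor whose minimal projections have trace $s$. It contains the element $d$ of minimal $L^2$-norm in the closed convex hull of $\{ae_Ba^*\mid a\in\mathcal U(A)\}$. We have $d\geq0$, $\Tr(d)\leq1$ and $\langle d1,1\rangle\geq1-\varepsilon^2$. Hence $s(1-\varepsilon^2)\leq s\|d\|\leq\Tr(d)\leq1$. The other inequality follows by symmetry.
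\end{proof}

\subsection*{\bf Strong primeness and free products}

A $\rm II_1$ factor $P$ is \textit{strongly prime} if for any $\rm II_1$ factors $B,A_1,A_2$ with $P\ovt B=A_1\ovt A_2$, one has $A_1\preceq B$ or $A_2\preceq B$ \cite[Lemma 3.5]{Is16}.

\begin{Thm}[{\cite[Theorem C, Propositions 3.6 and 3.7, Section 6]{Is16}}]\label{Isono}
A free product of diffuse tracial von Neumann algebras is strongly prime. A strongly prime factor $P$ is full and satisfies $\cF(P\ovt B)=\cF(P)\cF(B)$ for all $\rm II_1$ factors $B$. Every group in $\Sf$ is the fundamental group of a separable strongly prime factor.
\end{Thm}

\begin{Thm}\label{free}
Let $A_n,B_n$, $n\in\N$, be $\rm II_1$ factors.
\begin{itemize}
\item[$(1)$] {\rm\cite[Theorem 1.5]{DR99}} We have $(*_nA_n)^t\simeq *_nA_n^t$ for all $t>0$.
\item[$(2)$] {\rm(\cite[Main Theorem]{HU15}, in the form given in \cite[Section 6]{Is16})} If all $A_n,B_n$ are non-amenable and non-prime, and $*_nA_n\simeq *_nB_n$, then $A_n\simeq B_n$ for all $n$ after a permutation of the indices.
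\end{itemize}
\end{Thm}

In (1), the case $t>1$ follows from the case $t<1$ applied to $*_nA_n^t$.

\subsection*{\bf The groups}

We fix a torsion-free cocompact lattice $G$ in ${\rm Sp}(2,1)$. It is a hyperbolic group with property (T), and $\Out(G)$ is finite by Mostow rigidity. We put
$$\Gamma:=G*\langle b\rangle,\qquad\langle b\rangle\simeq\Z.$$
This is a torsion-free non-amenable hyperbolic group, so its non-trivial elements have cyclic centralizers. We fix a finite generating set $S\subset\Gamma$ containing a Kazhdan set of $G$.

A unitary representation is \textit{weakly mixing} if it has no non-zero finite dimensional subrepresentation. Its tensor product with any representation is then weakly mixing. A representation which permutes the summands of an orthogonal decomposition with infinite orbits is weakly mixing.

\begin{Lem}\label{groups}
The following statements hold true.
\begin{itemize}
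\item[$(1)$] There is a free subgroup $\Sigma\leq G$ of infinite rank such that any $\beta\in\Aut(G)$ with $\beta(\Sigma)\cap\Sigma\neq\{e\}$ is of the form $\Ad\gamma$ with $\gamma\in\Sigma$.
\item[$(2)$] Up to an inner automorphism, any $\alpha\in\Aut(\Gamma)$ satisfies $\alpha(G)=G$ and $\alpha(b)=g_0b^{\pm1}h_0$ for some $g_0,h_0\in G$.
\end{itemize}
\end{Lem}
\begin{proof}
(1) A non-elementary hyperbolic group without non-trivial finite normal subgroups contains malnormal free subgroups of any finite rank \cite[Theorem 2.24 and Proposition 4.33]{DGO17}. This applies to $\Aut(G)$, which contains $G$ with finite index and with trivial centralizer. So $\Aut(G)$ contains a malnormal $L_0\simeq\F_2$. Inductively, take malnormal subgroups $\langle a_n\rangle*L_n\leq L_{n-1}$ of rank three, with $L_n\simeq\F_2$.

Malnormality is transitive, and free factors are malnormal. Also, if $L\leq L'$ is malnormal, then so is $A*L\leq A*L'$ for any group $A$. Hence each $\langle a_1,\dots,a_n\rangle$ is malnormal in $\Aut(G)$, and so is their union, which is free on the $a_n$. Choose $n_0<n_1<\cdots$ such that all $a_{n_l}$ have the same image in $\Out(G)$. The elements $a_{n_l}a_{n_0}^{-1}$, $l\geq1$, generate a free factor $\Sigma$ of this union. It lies in $G$ and is malnormal in $\Aut(G)$, as required.

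(2) By property (T), the groups $\alpha^{\pm1}(G)$ fix vertices of the Bass--Serre tree, so they are conjugate into $G$. As $G$ is malnormal in $\Gamma$, we may assume $\alpha(G)=G$. Write $\alpha(b)=g_0wh_0$, where $g_0,h_0\in G$ and the reduced word $w$ begins and ends with a power of $b$. The same is true of all non-zero powers of $w$, so there is no cancellation in alternating products of such powers and elements of $G\setminus\{e\}$. Since $b\in\langle G,w\rangle$, it is a power of $w$. Hence $w=b^{\pm1}$.
\end{proof}

\section{\bf Some observations on factors over Stone spaces}\label{construction}

\begin{Def}\upshape
A \textit{system} consists of the following data.
\begin{itemize}
\item An infinite compact metrizable totally disconnected space $X$, whose set $I$ of isolated points is dense. We put $\partial X:=X\setminus I$.
\item For each $i\in I$, a strongly prime $\rm II_1$ factor $P_i$ and a homomorphism $\pi_i\colon\Gamma\to\mathcal U(P_i)$, such that
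\begin{equation}\label{outer}
\limsup_{i\to\infty}|\tau(\pi_i(g))|<1\quad\text{for all }g\in\Gamma\setminus\{e\}.
\end{equation}
\end{itemize}
Here $i\to\infty$ means that $i$ leaves every finite subset of $I$. The system is \textit{weakly mixing} if for every $i$ the representation $\Ad\pi_i|_G$ on $L^2(P_i)\ominus\C$ is weakly mixing.
\end{Def}

Fix a system. Put $\cP:=\overline\bigotimes_{i\in I}P_i$, and let $C(X,\Gamma)$ be the group of locally constant functions from $X$ to $\Gamma$. We define $M(X)$ as the tracial von Neumann algebra generated by $\cP$ and a unitary representation $(u_f)_{f\in C(X,\Gamma)}$ with the following properties:
\begin{itemize}
\item $\Ad u_f$ acts on $\cP$ as $\bigotimes_i\Ad\pi_i(f(i))$;
\item if $f|_{\partial X}=e$, so that $f$ has finite support, then $u_f=\bigotimes_i\pi_i(f(i))$;
\item if $f|_{\partial X}\neq e$, then $E_\cP(u_f)=0$.
\end{itemize}
These conditions determine the trace on a dense $*$-subalgebra, so $M(X)$ is unique. To see that it exists, choose a continuous retraction of $X$ onto its closed subset $\partial X$. This gives a decomposition $C(X,\Gamma)=(\bigoplus_I\Gamma)\rtimes C(\partial X,\Gamma)$, and we can take
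$$M(X)=\cP\rtimes C(\partial X,\Gamma).$$
We identify $g\in\Gamma$ with a constant function, so that $u_g$ is defined.

For a clopen set $U\subset X$, let $M(U)$ be generated by the $P_i$ with $i\in U$ and the $u_f$ with $f$ supported in $U$. The definition of the trace gives
$$M(X)=M(U)\ovt M(X\setminus U).$$
If $U$ is infinite, then $M(U)$ is the algebra of the restricted system. If $U$ is finite, it is $\overline\bigotimes_{i\in U}P_i$. For $x\in X$, we put
$$M_x:=\bigvee\{M(U)\mid U\text{ clopen},\ x\notin U\}.$$
Then $M(X)=P_x\ovt M_x$ if $x\in I$. If $x\in\partial X$, then $\cP\subset M_x$ and $M(X)=M_x\rtimes\Gamma$, with canonical unitaries $u_g$. In both cases $M_x$ is regular and $M(X)\not\preceq M_x$.

\begin{Lem}\label{full}
We have $\cP'\cap M(X)=\C$. If the system is weakly mixing, then $\Ad u|_G$ is weakly mixing on $L^2(M(X))\ominus\C$, and $M(X)$ is a full $\rm II_1$ factor.
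\end{Lem}
\begin{proof}
If $f|_{\partial X}\neq e$, then $f$ takes some value $g\neq e$ at infinitely many $i\in I$. Suppose $\Ad u_f$ is inner on $\cP$. Then along these $i$ we have $\sup_{z\in\mathcal U(P_i)}\|[\pi_i(g),z]\|_2\to0$, so $|\tau(\pi_i(g))|\to1$. This contradicts \eqref{outer}. Thus $C(\partial X,\Gamma)$ acts outerly, which proves the first assertion.

The representation of $G$ on $L^2(\cP)\ominus\C$ is a direct sum of tensor products of the weakly mixing representations $L^2(P_i)\ominus\C$. The complement of $L^2(\cP)$ is the direct sum of the spaces $L^2(\cP)u_f$, indexed by $C(\partial X,\Gamma)\setminus\{e\}$, and $G$ permutes them with cyclic stabilizers. This proves weak mixing, and fullness follows from property (T).
\end{proof}

\begin{Lem}\label{dichotomy}
Let $M(X)=A\ovt B$ with $\rm II_1$ factors $A,B$, and let $x\in X$. Then exactly one of the conditions $A\preceq M_x$ and $B\preceq M_x$ holds.
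\end{Lem}
\begin{proof}
By (T3), they cannot both hold. If $x\in I$, one of them holds by strong primeness. Let $x\in\partial X$ and assume $A\not\preceq M_x$. By \cite[Corollary F.14]{BO08}, there is an abelian $A_0\subset A$ with $A_0\not\preceq M_x$. Theorem \ref{PV} applied to $A_0$ shows that $B$ is amenable relative to $M_x$. Since $B$ is regular and $\Gamma$ is non-amenable, the same theorem applied to $B$ gives $B\preceq M_x$.
\end{proof}

We write $\lambda$ for the regular representation of any group.

\begin{Lem}\label{discrete}
There is $\eta>0$ with the following property. Consider a weakly mixing system, an automorphism $\alpha$ and an endomorphism $\beta$ of $\Gamma$. If a unitary $V\in M(X)\ovt L\Gamma$ satisfies
$$\|(u_g\otimes\lambda_{\beta(g)})V-V(u_g\otimes\lambda_{\alpha(g)})\|_2\leq\eta\quad\text{for all }g\in S,$$
then $\beta=\Ad h\circ\alpha$ for some $h\in\Gamma$.
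\end{Lem}
\begin{proof}
Choose $\eta\leq1/2$ such that, in any representation of $\Gamma$, a unit vector which is $\eta$-invariant under $S$ is within $1/4$ of a $G$-invariant vector. We use the representation $\xi\mapsto(u_g\otimes\lambda_{\beta(g)})\xi(u_g\otimes\lambda_{\alpha(g)})^*$.

By Lemma \ref{full}, its $G$-invariant vectors lie in $\C\otimes\ell^2(\Gamma)$. They are supported on the finite $G$-orbits of the action $h\mapsto\beta(g)h\alpha(g)^{-1}$. If $h$ and $h'$ have finite orbits, then $h^{-1}h'$ centralizes a finite index subgroup of $\alpha(G)$, and so $h=h'$. Hence $\|V-c(1\otimes\lambda_h)\|_2\leq1/4$ for some $h\in\Gamma$ and some scalar $c$ with $|c|\geq3/4$. For $g\in S$ we obtain $\|\lambda_{\beta(g)h}-\lambda_{h\alpha(g)}\|_2\leq4/3<\sqrt2$, so that $\beta(g)h=h\alpha(g)$.
\end{proof}

\section{\bf Rigidity of isomorphisms}

The aim of this section is to prove the following theorem.

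\begin{Thm}\label{rigidity}
Let $(X,(P_i,\pi_i)_{i\in I})$ and $(Y,(Q_j,\rho_j)_{j\in J})$ be systems with isomorphic factors, and assume that the first one is weakly mixing. Then there are a homeomorphism $\psi\colon X\to Y$ and a locally constant map $Y\ni y\mapsto\beta_y\in\Aut(\Gamma)$ with the following properties.
\begin{itemize}
\item[$(1)$] As $i\to\infty$, we have
$$\sup_{g\in G}\Big|\,|\tau(\pi_i([g,b]))|-|\tau(\rho_{\psi(i)}\circ\beta_{\psi(i)}([g,b]))|\,\Big|\to0.$$
\item[$(2)$] For all sufficiently large finite sets $F\subset I$, there is $s_F>0$ such that
$$\overline{\textstyle\bigotimes}_{i\in F}P_i\simeq\big(\overline{\textstyle\bigotimes}_{i\in F}Q_{\psi(i)}\big)^{s_F},$$
and $s_F\to1$ as $F$ increases to $I$.
\end{itemize}
\end{Thm}

\begin{proof}
We identify the two factors and call the result $M$. For the second system, we write $\cQ$, $v_f$, $N(V)$ and $N_y$ in place of $\cP$, $u_f$, $M(U)$ and $M_x$. By Lemma \ref{full}, $M$ and all its tensor factors are full.

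\bigskip\noindent
{\bf Step 1. There is a homeomorphism $\psi\colon X\to Y$ with $M(U)\sim N(\psi(U))$ for all clopen $U\subset X$.}

\smallskip
Fix $y\in Y$ and consider the clopen sets $U\subset X$ with $M(U)\preceq N_y$. This family is closed under clopen subsets, and under disjoint unions by (T3). By Lemma \ref{dichotomy}, it contains exactly one of $U$ and $X\setminus U$ for each $U$. So it is a maximal ideal, and there is a unique point $\varphi(y)\in X$ such that
$$M(U)\preceq N_y\iff\varphi(y)\notin U.$$
We define $\psi\colon X\to Y$ in the same way, exchanging the systems.

Assume $\varphi(y)\in U$. The algebra $N_y$ is generated by an increasing sequence of tensor factors $N(Y\setminus W_n)$, where the $W_n$ are clopen neighborhoods of $y$. By Lemma \ref{unions}(2) and (T1), there is a clopen neighborhood $W$ of $y$ such that
\begin{equation}\label{local}
M(X\setminus U)\preceq N(Y\setminus W)\quad\text{and}\quad N(W)\preceq M(U).
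\end{equation}
The first relation gives $\varphi(W)\subset U$, so $\varphi$ is continuous. The second gives $\psi(x)\notin W$ for all $x\notin U$. Thus $\psi(x)=y$ forces $x$ to lie in every clopen neighborhood of $\varphi(y)$, that is, $\varphi\circ\psi=\id$. By symmetry, $\psi$ is a homeomorphism with inverse $\varphi$.

By compactness and \eqref{local}, $\psi(U)$ is a finite disjoint union of clopen sets $W$ with $N(W)\preceq M(U)$. So $N(\psi(U))\preceq M(U)$ by (T3). The opposite relation holds by symmetry.

\bigskip\noindent
{\bf Step 2. For $x\in\partial X$, the subfactors $M_x$ and $N_{\psi(x)}$ are unitarily conjugate.}

\smallskip
Put $y:=\psi(x)\in\partial Y$. We have $M(U)\preceq N_y$ whenever $x\notin U$, so $M_x$ is amenable relative to $N_y$ by Lemma \ref{unions}(1). Since $M_x$ is regular, Theorem \ref{PV} gives $M_x\preceq N_y$. By symmetry $N_y\preceq M_x$. Both subfactors are irreducible by Lemma \ref{full}, so Lemma \ref{conjugacy} applies.

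\bigskip\noindent
{\bf Step 3. The subfactors $\cP$ and $\cQ$ are unitarily conjugate.}

\smallskip
We have to assemble the unitaries of Step 2 into a single one. Let $y=\psi(x)\in\partial Y$ and $wM_xw^*=N_y$. The normalizer of $N_y$ is $\bigcup_g\mathcal U(N_y)v_g$, so there is $\alpha_y\in\Aut(\Gamma)$ with $wu_gw^*\in\mathcal U(N_y)v_{\alpha_y(g)}$. Define trace preserving embeddings $\delta_y,\delta_y'\colon M\to M\ovt L\Gamma$ by
$$\delta_y(au_f)=au_f\otimes\lambda_{\alpha_y(f(x))}\quad(a\in\cP),\qquad
\delta_y'(av_f)=av_f\otimes\lambda_{f(y)}\quad(a\in\cQ).$$
Up to $\alpha_y$, these are the dual coactions of $M_x\rtimes\Gamma$ and $N_y\rtimes\Gamma$. With $V_y:=\delta_y'(w)^*(w\otimes1)$, we have
\begin{equation}\label{coaction}
\delta_y'=\Ad V_y\circ\delta_y,\quad\text{and in particular}\quad
\delta_y'(u_g)=V_y(u_g\otimes\lambda_{\alpha_y(g)})V_y^*.
\end{equation}
The map $y\mapsto\delta_y'(z)$ is locally constant for $z$ in a dense subalgebra, so it is $\|\cdot\|_2$-continuous for all $z\in M$. Applying Lemma \ref{discrete} to $V_{y'}^*V_y$ for $y'$ near $y$, we see that the class of $\alpha_y$ in $\Out(\Gamma)$ is locally constant. We change each $\alpha_y$ by an inner automorphism, and $\delta_y$ and $V_y$ accordingly, so that $y\mapsto\alpha_y$ is locally constant and \eqref{coaction} still holds.

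Put $C:=C(\partial Y,\Gamma)$. The formula $\tilde f(y):=\alpha_y(f(\varphi(y)))$ defines an isomorphism from $C(\partial X,\Gamma)$ onto $C$. Consider the dual coactions $\delta,\delta'\colon M\to M\ovt LC$ given by
$$\delta(au_f)=au_f\otimes\lambda_{\tilde f}\quad(a\in\cP),\qquad
\delta'(av_f)=av_f\otimes\lambda_{f|_{\partial Y}}\quad(a\in\cQ).$$
We claim that they are unitarily conjugate.

Take a sequence of finite clopen partitions of $\partial Y$, with mesh tending to $0$, such that $\alpha_y$ is constant on every piece. For the $k$-th partition, choose one point in each piece, say $y_1,\dots,y_m$, and identify $\Gamma^m$ with the subgroup of $C$ of functions constant on the pieces. Applying $\delta_{y_1},\dots,\delta_{y_m}$ successively to the tensor component $M$, we get an embedding $\delta^{(k)}\colon M\to M\ovt L(\Gamma^m)\subset M\ovt LC$. We define $\delta'^{(k)}$ in the same way. These maps have the following properties:
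\begin{itemize}
\item $\delta'^{(k)}=\Ad V_k\circ\delta^{(k)}$ for a unitary $V_k$, by \eqref{coaction};
\item $\delta^{(k)}\to\delta$ and $\delta'^{(k)}\to\delta'$ pointwise in $\|\cdot\|_2$;
\item $\delta^{(k)}(u_g)=\delta(u_g)$ for all $g\in\Gamma$.
\end{itemize}
Hence $\|[V_l^*V_k,\delta(u_g)]\|_2\to0$ as $k,l\to\infty$. The only vectors of $L^2(M\ovt LC)$ which commute with $\delta(u_g)$ for all $g\in G$ are the scalars. This follows from Lemma \ref{full} and the fact that $G$ acts on $C\setminus\{e\}$ with cyclic stabilizers. By property (T), the distance from $V_l^*V_k$ to the scalars tends to $0$. After passing to a subsequence and multiplying by scalars, $V_k$ converges in $\|\cdot\|_2$ to a unitary $V$. Then $\delta'=\Ad V\circ\delta$, which is the claim.

Suppose $\cP\not\preceq\cQ$. Then there are $a_n\in\mathcal U(\cP)$ with $\|E_\cQ(a_nv_f^*)\|_2\to0$ for all $f$. It follows that $\|E_{M\otimes1}(T_1\delta'(a_n)T_2)\|_2\to0$, first for $T_1,T_2$ of the form $z\otimes\lambda_f$, and then for all $T_1,T_2\in M\ovt LC$. This contradicts $V^*\delta'(a_n)V=a_n\otimes1$. So $\cP\preceq\cQ$. Exchanging $\delta$ and $\delta'$, we get $\cQ\preceq\cP$. Since $C$ is torsion-free, Lemma \ref{conjugacy} completes this step.

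\bigskip\noindent
{\bf Step 4. Comparison of flips.}

\smallskip
We conjugate the second system by a unitary and assume $\cP=\cQ$. Step 1 and \eqref{coaction} remain valid, with new unitaries $V_y$. Each $u_g$ normalizes $\cQ$, so it belongs to $\mathcal U(\cQ)v_f$ for some $f$, which is uniquely determined on $\partial Y$. Put $\beta_y(g):=f(y)$ for $y\in\partial Y$. Then $\beta_y$ is an endomorphism of $\Gamma$, and it is locally constant in $y$ because $\Gamma$ is finitely generated. Since $\delta_y'(u_g)=u_g\otimes\lambda_{\beta_y(g)}$, it is an automorphism by \eqref{coaction} and Lemma \ref{discrete}. Using a retraction, we extend $y\mapsto\beta_y$ to a locally constant map from $Y$ to $\Aut(\Gamma)$. With $f_g(y):=\beta_y(g)$, we then have
$$u_g=c_gv_{f_g},\qquad c_g\in\mathcal U(\cQ),\quad g\in\Gamma.$$

For a finite set $E\subset I$, put $\sigma_E:=\sigma_{M(E)}$ and $\sigma_E':=\sigma_{N(\psi(E))}$. By Step 1 and (T2), there is a unitary $Z_E\in M\ovt M$ with $\sigma_E'=\Ad Z_E\circ\sigma_E$. The unitary $u_g$ is the product of an element of $M(E)$ and an element of $M(E)^c$, so $\sigma_E$ fixes $u_g\otimes u_g$. For the same reason, $\sigma_E'$ fixes $v_{f_g}\otimes v_{f_g}$. If $F\subset I$ is finite and disjoint from $E$, then $\sigma_E'$ is the identity on $N(\psi(F))\ovt N(\psi(F))$. Therefore
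$$\|[Z_E,u_g\otimes u_g]\|_2=\|\sigma_E'(c_g\otimes c_g)-c_g\otimes c_g\|_2\leq4\|c_g-E_{N(\psi(F))}(c_g)\|_2.$$
The right hand side does not depend on $E$, and tends to $0$ as $F$ increases to $I$. By Lemma \ref{full} and property (T), $Z_E$ is then close to a scalar. So there are numbers $\varepsilon_F>0$, tending to $0$ as $F$ increases to $I$, such that
\begin{equation}\label{flips}
\|\sigma_E(T)-\sigma_E'(T)\|_2\leq\varepsilon_F\|T\|\quad\text{for all }T\in M\ovt M\text{ and all finite }E\subset I\setminus F.
\end{equation}

\bigskip\noindent
{\bf Step 5. Proof of (1).}

\smallskip
Put $\pi_i':=\rho_{\psi(i)}\circ\beta_{\psi(i)}$ and fix $g\in\Gamma$. We have
\begin{align*}
\sigma_{\{i\}}(u_g\otimes1)&=(\pi_i(g)^*\otimes\pi_i(g))(u_g\otimes1),\\
\sigma'_{\{i\}}(v_{f_g}\otimes1)&=(\pi_i'(g)^*\otimes\pi_i'(g))(v_{f_g}\otimes1).
\end{align*}
As $i\to\infty$, the element $c_g\otimes1$ is asymptotically fixed by $\sigma'_{\{i\}}$, and $c_g$ asymptotically commutes with $\pi_i'(g)$. Hence \eqref{flips} gives
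$$\|\pi_i(g)^*\otimes\pi_i(g)-\pi_i'(g)^*\otimes\pi_i'(g)\|_2\to0.$$
This means that $\phi_i(g):=|\tau(\pi_i'(g)^*\pi_i(g))|^2$ tends to $1$.

The $\phi_i$ are normalized positive definite functions on $\Gamma$. By property (T), they tend to $1$ uniformly on $G$. Since $(1-\phi_i)^{1/2}$ is subadditive and $\phi_i(b)\to1$, the convergence is also uniform on $\{[g,b]\mid g\in G\}$. Now (1) follows from the inequality
$$\big|\,|\tau(\pi_i(h))|-|\tau(\pi_i'(h))|\,\big|\leq\min_{|c|=1}\|\pi_i(h)-c\pi_i'(h)\|_2=\big(2-2\phi_i(h)^{1/2}\big)^{1/2},\qquad h\in\Gamma.$$

\bigskip\noindent
{\bf Step 6. Proof of (2).}

\smallskip
Let $E,F\subset I$ be finite and disjoint. By \eqref{slice} and \eqref{flips}, any $z\in\mathcal U(N(\psi(E)))$ satisfies $\|z-E_{M(E)}(z)\|_2\leq\varepsilon_F$. So $\|[a,z]\|_2\leq2\varepsilon_F$ for all $a\in\mathcal U(M(F))$. As $E$ is arbitrary, this holds for all unitaries $z$ in $\overline\bigotimes_{j\notin\psi(F)}Q_j$. The commutant of this algebra in $\cQ$ is $N(\psi(F))$, and $a$ belongs to $\cP=\cQ$. Averaging $zaz^*$ over $z$, we get
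$$\|a-E_{N(\psi(F))}(a)\|_2\leq2\varepsilon_F\quad\text{for all }a\in\mathcal U(M(F)).$$
The same argument applies with the two systems exchanged. So (2) follows from Step 1 and Lemma \ref{close}.
\end{proof}

\section{\bf Factors with prescribed scaling}\label{scaling}

Throughout this section, $\Lambda\leq\R_+^*$ is a countable group and $T$ is a countable commutative monoid, written multiplicatively, which contains $\Lambda$ as a subgroup of its group of units. We construct factors for which amplification by $t\in\Lambda$ corresponds to multiplication by $t$ in $T$.

\subsection*{\bf A measure with values in a monoid}

A commutative monoid has \textit{refinement} if, whenever $a_1a_2=c_1c_2$, there are elements $x_{kl}$ with $a_k=x_{k1}x_{k2}$ and $c_l=x_{1l}x_{2l}$. By induction, the analogous statement then holds for all finite products. The next two lemmas are adaptations of known constructions, see \cite{Do83,We98}. We include proofs.

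\begin{Lem}\label{refinement}
Every countable commutative monoid is a submonoid of a countable commutative monoid with refinement.
\end{Lem}
\begin{proof}
It suffices to refine one equation $a_1a_2=c_1c_2$ in a monoid $T$, since we can then take an increasing union. Adjoin four commuting variables $x_{kl}$ to $T$, subject to the four required relations. We show that $T$ embeds in the result.

Give degree $0$ to $T$, degree $1$ to $x_{11},x_{22}$, and degree $-1$ to $x_{12},x_{21}$. The relations preserve the degree. In a monomial of degree $0$, pair each variable of degree $1$ with one of degree $-1$, and replace each pair by $a_1,a_2,c_1$ or $c_2$ according to the relations. Exchanging the partners of two pairs either changes nothing, or exchanges $a_1a_2$ and $c_1c_2$. So the resulting element of $T$ does not depend on the pairing. It is therefore unchanged when a relation is applied to the monomial. This gives a left inverse to the map from $T$.
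\end{proof}

From now on we enlarge $T$ and assume that it has refinement. Let $\Sigma\leq G$ be as in Lemma \ref{groups}(1). We call a subset of a topological space \textit{large} if it is infinite, compact and open.

\begin{Lem}\label{measure}
There are a second countable, locally compact, totally disconnected Hausdorff space $\Omega$, an action of $\Sigma$ on $\Omega$ by homeomorphisms, and a $\Sigma$-invariant map $\mu$ from the compact open subsets of $\Omega$ to $T$ with the following properties. Here $I$ denotes the set of isolated points of $\Omega$.
\begin{itemize}
\item[$\rm(a)$] We have $\mu(\emptyset)=1$ and $\mu(U\sqcup V)=\mu(U)\mu(V)$. For $i\in I$, we have $t_i:=\mu(\{i\})\in\Lambda$.
\item[$\rm(b)$] Every element of $T$ is $\mu(U)$ for a large set $U$, which can be chosen disjoint from any given compact set.
\item[$\rm(c)$] For every $t\in\Lambda$, every large set contains some $i\in I$ with $t_i=t$.
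\item[$\rm(d)$] If $U,V$ are large and $\mu(U)=\mu(V)$, then $\gamma U=V$ for some $\gamma\in\Sigma$.
\item[$\rm(e)$] The stabilizers of distinct points $i,j\in I$ satisfy $\Sigma_i\not\subset\Sigma_j$.
\end{itemize}
\end{Lem}
\begin{proof}
We build a countable Boolean ring in stages. At each stage we have finitely many disjoint \textit{pieces}. Each piece has a weight in $T$ and is declared to be big or small. Small pieces have weights in $\Lambda$ and are never divided. We define $\mu$ on unions of pieces as the product of the weights. There are three operations.
\begin{itemize}
\item Add a new big piece of a given weight.
\item Given $t\in\Lambda$, divide a big piece of weight $c$ into a small piece of weight $t$ and a big piece of weight $t^{-1}c$.
\item Let $U$ be a union of big pieces of weights $c_1,\dots,c_m$, $m\geq1$, and of small pieces of total weight $t$. Given a factorization $\mu(U)=a_1a_2$, refine the equation $(t^{-1}a_1)a_2=c_1\cdots c_m$, and divide each of these big pieces into two big pieces accordingly. This gives $U=U_1\sqcup U_2$ with $\mu(U_k)=a_k$, where the small pieces are put in $U_1$.
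\end{itemize}
Only countably many requests arise, and we arrange that each is met at some stage. Let $\Omega$ be the Stone space of the resulting Boolean ring. Its isolated points are the small pieces, and a union of pieces is large if and only if it contains a big piece. So we have (a), (b), (c), and the following property.
\begin{itemize}
\item[$(*)$] If $U$ is large and $\mu(U)=a_1a_2$, then $U=U_1\sqcup U_2$ with $U_k$ large and $\mu(U_k)=a_k$.
\end{itemize}

A \textit{matching} is a bijection $U_k\mapsto V_k$ between two finite families of disjoint compact open sets such that $\mu(U_k)=\mu(V_k)$, and $U_k,V_k$ are both large or both singletons. Any matching can be refined and extended so that a given compact open set $A$ becomes a union of sets $U_k$. Indeed, the part of $A$ outside $\bigcup_kU_k$ is matched by using (b) and (c). If $A$ divides $U_k$ into two large sets, we divide $V_k$ by $(*)$. If one of the two parts is finite, we remove from $V_k$ isolated points with the same weights, using (c). The remainders have the same measure because these weights are invertible.

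By a back-and-forth argument, any matching is induced by a $\mu$-preserving homeomorphism of $\Omega$. In particular, for $U,V$ as in (d), such a homeomorphism maps $U$ onto $V$. For $i\neq j$ in $I$, such a homeomorphism fixes $i$ and maps $j$ to a different point of the same weight. Countably many homeomorphisms suffice for these purposes, and we let a free basis of $\Sigma$ act by them.
\end{proof}

\subsection*{\bf The factors at the isolated points}

Let $\tilde I:=G\times_\Sigma I$ be the induced $G$-set. It contains $I$, and the stabilizer in $G$ of $i\in I$ is $\Sigma_i$. All $G$-orbits in $\tilde I$ are infinite, since $\Sigma$ has infinite index. Consider the wreath product
$$H:=\Big(\bigoplus_{i\in\tilde I}\langle b_i\rangle\Big)\rtimes G,\qquad\langle b_i\rangle\simeq\Z,\quad gb_ig^{-1}=b_{gi}.$$
For $i\in I$, let $q_i\colon\Gamma\to H$ be the homomorphism which is the identity on $G$ and sends $b$ to $b_i$.

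Let $\Lambda'$ be the group generated by $\Lambda$ and $2$, and put
$$D_0:=\mathop{*}_{t\in\Lambda'}(LG)^t,\qquad D:=LH\ovt D_0.$$
By Theorem \ref{free}(1), we have $\Lambda'\subset\cF(D)$. We regard $LG$ as the free component of $D_0$ with $t=1$. Define $\kappa\colon H\to\mathcal U(D)$ by $\kappa(h):=\lambda_h\otimes\lambda_{\bar h}$, where $\bar h$ is the image of $h$ in $G$. Then $\tau(\kappa(h))=0$ for $h\neq e$.

By Theorem \ref{Isono}, there is a strongly prime factor $N_0$ with $\cF(N_0)=\{1\}$. We put
$$P:=(N_0\ovt N_0)*D*D*\cdots.$$

\begin{Lem}\label{P}
All amplifications of $P$ are strongly prime, and $\cF(P^{\ovt n})=\{1\}$ for all $n\geq1$.
\end{Lem}
\begin{proof}
By Theorem \ref{free}(1), $P^t\simeq(N_0\ovt N_0)^t*D^t*D^t*\cdots$, which is strongly prime by Theorem \ref{Isono}. If $P^t\simeq P$, then by Theorem \ref{free}(2), $(N_0\ovt N_0)^t$ is isomorphic to $N_0\ovt N_0$ or to $D$. Since $\cF(N_0\ovt N_0)=\{1\}$ and $2\in\cF(D)$, the first case holds and $t=1$. The assertion on tensor powers follows from Theorem \ref{Isono}.
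\end{proof}

For each $t\in\Lambda$, we fix a decomposition $P^t=D*D_t'$ with a $\rm II_1$ factor $D_t'$. We also fix a unitary $w_t\in D_t'$ such that $\|w_t-1\|_2\leq1/10$ and $c:=|\tau(w_t)|<1$, with $c$ independent of $t$. For $i\in I$, we define
$$P_i:=P^{t_i},\qquad\pi_i(g):=\kappa(g)\quad(g\in G),\qquad\pi_i(b):=\kappa(b_i)w_{t_i}.$$
The term $\kappa(b_i)$ records the point $i$, and the perturbation $w_{t_i}$ ensures \eqref{outer}. If $h\in\Gamma$ is a word with at most two letters $b^{\pm1}$, then $\|\pi_i(h)-\kappa(q_i(h))\|_2\leq1/5$. For such $h$ we thus have
\begin{equation}\label{labels}
|\tau(\pi_i(h))|\geq\tfrac45\ \text{ if }q_i(h)=e,\qquad|\tau(\pi_i(h))|\leq\tfrac15\ \text{ if }q_i(h)\neq e.
\end{equation}

\begin{Lem}\label{system}
For every large $U\subset\Omega$, the data $(U,(P_i,\pi_i)_{i\in I\cap U})$ form a weakly mixing system. The associated factors satisfy $M(\gamma U)\simeq M(U)$ for all $\gamma\in\Sigma$.
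\end{Lem}
\begin{proof}
The isolated points are dense by Lemma \ref{measure}(c). We check \eqref{outer}, writing $w:=w_{t_i}$. The trace of $\pi_i(g)$ vanishes for $g\in G\setminus\{e\}$. Let $g=g_0b^{\epsilon_1}g_1\cdots b^{\epsilon_n}g_n$ be reduced, with $n\geq1$ and $\epsilon_k=\pm1$, so that $g_k\neq e$ whenever $\epsilon_k=-\epsilon_{k+1}$. Then
$$\pi_i(g)=\kappa(h_0)w^{\epsilon_1}\kappa(h_1)\cdots w^{\epsilon_n}\kappa(h_n).$$
For $0<k<n$, the element $h_k$ equals $g_kb_i$, $g_k$, $b_i^{-1}g_kb_i$ or $b_i^{-1}g_k$, according as the signs $(\epsilon_k,\epsilon_{k+1})$ are $(+,+)$, $(+,-)$, $(-,+)$ or $(-,-)$. In every case $h_k\neq e$. So the component of $\pi_i(g)$ with $n$ letters from $D_{t_i}'\ominus\C$ is obtained by replacing each $w^{\pm1}$ with $w^{\pm1}-\tau(w^{\pm1})$, and it has norm $(1-c^2)^{n/2}$. Hence $|\tau(\pi_i(g))|^2\leq1-(1-c^2)^n$ for all $i$.

The conjugation actions of $G$ on $H\setminus\{e\}$ and $G\setminus\{e\}$ have infinite orbits. Also, $L^2(D_0)\ominus L^2(LG)$ is a multiple of the coarse $LG$-bimodule. So $\Ad\kappa|_G$ is weakly mixing on $L^2(D)\ominus\C$. The space $L^2(P_i)\ominus L^2(D)$ is a multiple of the coarse $D$-bimodule, on which $\Ad\kappa|_G$ is a multiple of the regular representation. Thus the system is weakly mixing.

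Let $\gamma\in\Sigma$. Let $\hat\gamma\in\Aut(\Gamma)$ be the identity on $G$ and send $b$ to $\gamma b\gamma^{-1}$. Let $\theta$ be the automorphism of $P_{\gamma i}=P_i=D*D_{t_i}'$ which is the identity on $D$ and is $\Ad\kappa(\gamma)$ on $D_{t_i}'$. Then
$$\theta(\pi_{\gamma i}(b))=\kappa(b_{\gamma i})\kappa(\gamma)w\kappa(\gamma)^*=\kappa(\gamma)\kappa(b_i)w\kappa(\gamma)^*=\pi_i(\hat\gamma(b)),$$
so $\theta\circ\pi_{\gamma i}=\pi_i\circ\hat\gamma$. The maps $\theta\colon P_{\gamma i}\to P_i$ and $u_f\mapsto u_{\hat\gamma\circ f\circ\gamma}$ therefore preserve the defining conditions, and give an isomorphism $M(\gamma U)\to M(U)$.
\end{proof}

\begin{Pro}\label{classification}
For large sets $U,V\subset\Omega$ and $t>0$, we have
$$M(U)\simeq M(V)^t\quad\text{if and only if}\quad t\in\Lambda\ \text{ and }\ \mu(U)=t\mu(V).$$
In particular, $\cF(M(U))=\{t\in\Lambda\mid t\mu(U)=\mu(U)\}$.
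\end{Pro}
\begin{proof}
Fix $j_0\in I\cap V$, so that $M(V)^t\simeq P_{j_0}^t\ovt M(V\setminus\{j_0\})$.

Assume $t\in\Lambda$ and $\mu(U)=t\mu(V)$. Take $j_1\in I\setminus V$ with $t_{j_1}=tt_{j_0}$, and let $V'$ be obtained from $V$ by replacing $j_0$ with $j_1$. Then $M(V')\simeq M(V)^t$ and $\mu(V')=\mu(U)$. By Lemmas \ref{measure}(d) and \ref{system}, $M(U)\simeq M(V')$.

Conversely, assume $M(U)\simeq M(V)^t$. The factor $M(V)^t$ is associated with the system on $V$ in which $(P_{j_0},\pi_{j_0})$ is replaced by $P_{j_0}^t$ and the trivial homomorphism. So Theorem \ref{rigidity} provides a homeomorphism $\psi\colon U\to V$ and automorphisms $\beta_y$. We claim that, outside a finite set, $\psi$ is locally given by elements of $\Sigma$.

Let $W\subset U$ be a large set on which $x\mapsto\beta_{\psi(x)}$ is constant, with value $\beta$. Inner automorphisms do not affect the traces in Theorem \ref{rigidity}(1). So by Lemma \ref{groups}(2), we may assume $\beta(G)=G$ and $\beta(b)=g_0b^{\pm1}h_0$. For $g\in G$, both $[g,b]$ and $\beta([g,b])$ are words with at most two letters $b^{\pm1}$. By Theorem \ref{rigidity}(1) and \eqref{labels}, all but finitely many $i\in I\cap W$ satisfy
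$$q_i([g,b])=e\ \Longrightarrow\ q_{\psi(i)}(\beta([g,b]))=e\qquad\text{for all }g\in G.$$
Take such an $i$ and put $j:=\psi(i)$. If $g\in\Sigma_i$, then $g$ commutes with $b_i$, so $\beta(g)$ commutes with $q_j(\beta(b))=b_{g_0j}^{\pm1}g_0h_0$. This forces $\beta(g)$ to fix $g_0j\in\tilde I$. Thus the automorphism $\Ad g_0^{-1}\circ\beta|_G$ of $G$ maps $\Sigma_i$ into $\Sigma_j$. Since $\Sigma_i\neq\{e\}$ by Lemma \ref{measure}(e), Lemma \ref{groups}(1) shows that this automorphism is $\Ad\gamma$ for some $\gamma\in\Sigma$. The element $\gamma$ does not depend on $i$. Now $\Sigma_{\gamma i}=\gamma\Sigma_i\gamma^{-1}\subset\Sigma_j$, and so $j=\gamma i$ by Lemma \ref{measure}(e).

Since isolated points are dense, we conclude that there are a finite set $F_0\subset I\cap U$ and a finite clopen partition of $U\setminus F_0$ such that $\psi$ coincides with an element of $\Sigma$ on each piece. This is the claim. It implies
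\begin{equation}\label{preserve}
\mu(\psi(A))=\mu(A)\quad\text{for all clopen }A\subset U\setminus F_0.
\end{equation}
We may assume $j_0\in\psi(F_0)$. For all sufficiently large finite sets $F$ with $F_0\subset F\subset I\cap U$, Theorem \ref{rigidity}(2) reads
$$(P^{\ovt|F|})^{\mu(F)}\simeq(P^{\ovt|F|})^{s_Ft\mu(\psi(F))}.$$
By Lemma \ref{P} and \eqref{preserve}, we get
$$s_Ft=\frac{\mu(F)}{\mu(\psi(F))}=\frac{\mu(F_0)}{\mu(\psi(F_0))}.$$
Since $s_F\to1$, we have $t=\mu(F_0)/\mu(\psi(F_0))\in\Lambda$. Using \eqref{preserve} once more,
$$\mu(U)=\mu(F_0)\mu(U\setminus F_0)=t\mu(\psi(F_0))\mu(V\setminus\psi(F_0))=t\mu(V).\qedhere$$
\end{proof}

\section{\bf Proofs of main theorems}

\begin{proof}[Proof of Theorem \ref{thmB}]
Assume (i). Clearly $K_{e_j}\in\Sf$ and the family $(K_n)_n$ is increasing. By \eqref{countable}, $K_nK_{e_j}$ has countable index in $K_{n+e_j}$. So (ii) follows by induction on $\sum_jn_j$.

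Assume (ii). For each $n\in\mathcal D_k$, choose a countable subset $R_n\subset K_n$ which meets every coset of $\prod_{j:\,n_j>0}K_{e_j}$. Let $\Lambda_n$ be the group generated by $\bigcup_{m\leq n}R_m$. The groups $\Lambda_n$ are countable, they increase with $n$, and
\begin{equation}\label{generate}
K_n=\Lambda_n\prod_{j:\,n_j>0}K_{e_j}.
\end{equation}
Put $\Lambda:=\bigcup_n\Lambda_n$ and $\Lambda_0:=\{1\}$. The set
$$T:=\{(n,t\Lambda_n)\mid n\in\mathcal D_k\cup\{0\},\ t\in\Lambda\}$$
is a countable commutative monoid for the product
$$(m,s\Lambda_m)(n,t\Lambda_n):=(m+n,st\Lambda_{m+n}).$$
Its elements with $n=0$ form a copy of $\Lambda$, and the stabilizer of $(n,\Lambda_n)$ in $\Lambda$ is $\Lambda_n$. We apply Section \ref{scaling} to $\Lambda$ and $T$. Enlarging $T$ by Lemma \ref{refinement} does not change these stabilizers.

Choose large sets $U_j$ with $\mu(U_j)=(e_j,\Lambda_{e_j})$. Given $n\in\mathcal D_k$, use Lemma \ref{measure}(b) to form a disjoint union $U$ of large sets, of which $n_j$ have measure $\mu(U_j)$ for each $j$. Then $\mu(U)=(n,\Lambda_n)$. By Proposition \ref{classification},
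$$\overline{\textstyle\bigotimes}_j\,M(U_j)^{\ovt n_j}\simeq M(U)\qquad\text{and}\qquad\cF(M(U))=\Lambda_n.$$
By Theorem \ref{Isono}, there are separable strongly prime factors $A_j$ with $\cF(A_j)=K_{e_j}$. Put $M_j:=M(U_j)\ovt A_j$. These factors are separable and full. Removing the tensor components $A_j$ one at a time by Theorem \ref{Isono}, and using \eqref{generate}, we obtain
$$\cF\big(\overline{\textstyle\bigotimes}_j\,M_j^{\ovt n_j}\big)=\Lambda_n\prod_{j:\,n_j>0}K_{e_j}=K_n.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
The implication (i)$\Rightarrow$(ii) is trivial, and (ii)$\Rightarrow$(iii) follows from \eqref{countable}. Assume (iii). For $m,n\geq1$, put $K_{(m,0)}:=K_1$, $K_{(0,n)}:=K_2$ and $K_{(m,n)}:=K$. This family satisfies condition (ii) of Theorem \ref{thmB} with $k=2$, and so (i) holds.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
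Every countable subgroup of $\R_+^*$ belongs to $\Sf$ \cite{Po03}. So Theorem \ref{thmB} applies with $k=1$.
\end{proof}

\begin{thebibliography}{DGO17}
\small

\bibitem[BO08]{BO08} N.~P.~Brown and N.~Ozawa, \textit{$C^*$-algebras and finite-dimensional approximations}. Graduate Studies in Mathematics, 88. American Mathematical Society, Providence, RI, 2008.

\bibitem[CDI26]{CDI26} I.~Chifan, D.~Drimbe and A.~Ioana, \textit{Property (T) groups with arbitrarily long direct product decompositions}. Preprint, \texttt{arXiv:2612.06551}.

\bibitem[Ch79]{Ch79} E.~Christensen, \textit{Subalgebras of a finite algebra}. Math. Ann. {\bf 243} (1979), 17--29.

\bibitem[Co75]{Co75} A.~Connes, \textit{Classification of injective factors}. Ann. of Math. (2) {\bf 104} (1976), 73--115.

\bibitem[DGO17]{DGO17} F.~Dahmani, V.~Guirardel and D.~Osin, \textit{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}. Mem. Amer. Math. Soc. {\bf 245} (2017), no. 1156.

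\bibitem[Do83]{Do83} H.~Dobbertin, \textit{Refinement monoids, Vaught monoids, and Boolean algebras}. Math. Ann. {\bf 265} (1983), 473--488.

\bibitem[DR99]{DR99} K.~J.~Dykema and F.~R\u{a}dulescu, \textit{Compressions of free products of von Neumann algebras}. Math. Ann. {\bf 316} (2000), 61--82.

\bibitem[HU15]{HU15} C.~Houdayer and Y.~Ueda, \textit{Rigidity of free product von Neumann algebras}. Compos. Math. {\bf 152} (2016), 2461--2492.

\bibitem[IPP05]{IPP05} A.~Ioana, J.~Peterson and S.~Popa, \textit{Amalgamated free products of weakly rigid factors and calculation of their symmetry groups}. Acta Math. {\bf 200} (2008), 85--153.

\bibitem[Is16]{Is16} Y.~Isono, \textit{On fundamental groups of tensor product $\rm II_1$ factors}. J. Inst. Math. Jussieu {\bf 19} (2020), 1121--1139. \texttt{arXiv:1608.06426}.

\bibitem[IM19]{IM19} Y.~Isono and A.~Marrakchi, \textit{Tensor product decompositions and rigidity of full factors}. Ann. Sci. \'Ec. Norm. Sup\'er. (4) {\bf 55} (2022), 109--139. \texttt{arXiv:1905.09974}.

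\bibitem[Ke78]{Ke78} J.~Ketonen, \textit{The structure of countable Boolean algebras}. Ann. of Math. (2) {\bf 108} (1978), 41--89.

\bibitem[MV43]{MV43} F.~J.~Murray and J.~von Neumann, \textit{On rings of operators} IV. Ann. of Math. {\bf 44} (1943), 716--808.

\bibitem[OP03]{OP03} N.~Ozawa and S.~Popa, \textit{Some prime factorization results for type $\rm II_1$ factors}. Invent. Math. {\bf 156} (2004), 223--234.

\bibitem[OP07]{OP07} N.~Ozawa and S.~Popa, \textit{On a class of $\rm II_1$ factors with at most one Cartan subalgebra}. Ann. of Math. (2) {\bf 172} (2010), 713--749.

\bibitem[Po01]{Po01} S.~Popa, \textit{On a class of type $\rm II_1$ factors with Betti numbers invariants}. Ann. of Math. {\bf 163} (2006), 809--899.

\bibitem[Po03]{Po03} S.~Popa, \textit{Strong rigidity of $\rm II_1$ factors arising from malleable actions of w-rigid groups} I. Invent. Math. {\bf 165} (2006), 369--408.

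\bibitem[Po06]{Po06} S.~Popa, \textit{On the superrigidity of malleable actions with spectral gap}. J. Amer. Math. Soc. {\bf 21} (2008), 981--1000.

\bibitem[PV08a]{PV08a} S.~Popa and S.~Vaes, \textit{Actions of $\F_\infty$ whose $\rm II_1$ factors and orbit equivalence relations have prescribed fundamental group}. J. Amer. Math. Soc. {\bf 23} (2010), 383--403.

\bibitem[PV08b]{PV08b} S.~Popa and S.~Vaes, \textit{On the fundamental group of $\rm II_1$ factors and equivalence relations arising from group actions}. In Quanta of Maths, Clay Math. Proc. {\bf 11}, 2010, 519--541.

\bibitem[PV09]{PV09} S.~Popa and S.~Vaes, \textit{Group measure space decomposition of $\rm II_1$ factors and W$^*$-superrigidity}. Invent. Math. {\bf 182} (2010), 371--417.

\bibitem[PV12]{PV12} S.~Popa and S.~Vaes, \textit{Unique Cartan decomposition for $\rm II_1$ factors arising from arbitrary actions of hyperbolic groups}. J. Reine Angew. Math. {\bf 694} (2014), 215--239.

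\bibitem[Sa09]{Sa09} H.~Sako, \textit{Measure equivalence rigidity and bi-exactness of groups}. J. Funct. Anal. {\bf 257} (2009), 3167--3202.

\bibitem[We98]{We98} F.~Wehrung, \textit{Embedding simple commutative monoids into simple refinement monoids}. Semigroup Forum {\bf 56} (1998), 104--129.

\end{thebibliography}
\end{document}
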